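\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Rb}{\overline{\mathbb{R}}{}^{n}}
\newcommand{\inter}{\operatorname{int}}
\newcommand{\id}{\operatorname{id}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title[Omitted values and finite distortion]{Failure of Picard's theorem for mappings of finite distortion in space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that Rickman's Picard theorem does not extend to mappings of finite distortion. In every dimension $n\geq 3$ we construct a non-constant entire mapping that omits a Cantor set, although it is conformal outside a set of small measure and its distortion satisfies any prescribed integrability condition on that set. We also prove that under exponential integrability the omitted set has finite Hausdorff measure for a triple logarithmic gauge.
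\end{abstract}

\maketitle

\section{Introduction}
Let $f:\R^n\to\R^n$, $n\geq 3$, be a non-constant mapping of finite distortion and let $E=\Rb\setminus f(\R^n)$ be the set of its omitted values. If the distortion $K_f$ is bounded, then $E$ is finite by Rickman's Picard theorem \cite{R1}. See \cite{EL,BP} for other proofs and \cite{KaO} for an extension to quasiregular values. The set $E$ can have any finite number of points, as was shown by Rickman \cite{R2} for $n=3$ and by Drasin and Pankka \cite{DP} for all $n\geq3$.

Much of the theory of quasiregular mappings remains true when the distortion is only exponentially integrable. For entire mappings the natural form of this assumption is
\begin{equation}\label{mean}
\sup_{r\geq 1}\frac{1}{|B(0,r)|}\int_{B(0,r)}e^{pK_f}\,dx<\infty\qquad\text{for some }p>0.
\end{equation}
In the plane Picard's theorem holds under \eqref{mean} by the Sto\"ilow factorization. In space the modulus inequalities of Koskela and Onninen \cite{KO} imply that $E$ has zero conformal capacity. Rajala \cite{Ra} proved that integral control of the distortion makes $E$ finite, provided that $f$ has finite lower order. To our knowledge it has remained open whether this restriction on growth is needed, that is, whether Picard's theorem holds for the whole class. We show that it does not, and that no integrability condition restores it.

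Let us first record what remains true.

\begin{theorem}\label{thin}
Let $f:\R^n\to\R^n$ be a non-constant mapping of finite distortion that satisfies \eqref{mean}. Then $H^h(E)<\infty$, in the chordal metric, for the gauge function
\begin{equation}\label{gauge}
h(t)=\Big(\log\log\log\frac1t\Big)^{-n^2}.
\end{equation}
\end{theorem}

A set of zero capacity can have positive measure for the gauge $\log^{1-n}(1/t)$, so this improves the capacity bound by two logarithms. Our main result is that $E$ can nevertheless be uncountable.

\begin{theorem}\label{main}
Let $n\geq3$, let $\Phi:[1,\infty)\to[1,\infty)$ be any increasing function and let $\epsilon>0$. There is a non-constant locally quasiregular mapping $f:\R^n\to\R^n$ that omits a Cantor set and satisfies
$$\int_{\{K_f>1\}}\Phi(K_f)\,dx<\epsilon .$$
\end{theorem}

With $\Phi(t)=e^{t^2}$ this mapping satisfies \eqref{mean} for every $p$. Thus the assumption of finite lower order cannot be removed from Rajala's theorem. We deduce Theorem \ref{main} from the following result, which shows that no unbounded pointwise majorant is enough either.

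\begin{theorem}\label{slow}
Let $n\geq 3$ and let $\omega:[0,\infty)\to[1,\infty)$ be non-decreasing and unbounded. There is a non-constant locally quasiregular mapping $f:\R^n\to\R^n$ that omits a Cantor set and satisfies $K_f(x)\leq\omega(|x|)$ almost everywhere.
\end{theorem}

The mapping in Theorem \ref{slow} is an infinite composition. Each factor is a self-map of the sphere that has huge degree and is totally ramified over a prescribed finite set, with distortion independent of the degree. Mappings with large local index and bounded distortion were found by Rickman \cite{R3} for $n=3$ and by Pankka and Wu \cite{PW} in all dimensions. We need to prescribe the points and the exact form of the mapping near them, so we give a self-contained construction. Its interlaced tubes, and the moving of simple covers, go back to Rickman \cite{R2}, see also \cite{DP,PW}. The detailed deformation and sheet constructions of those papers are replaced here by one extension result, Lemma \ref{ext}.

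Finally, this lemma gives no explicit bound for the distortion. Hence the examples say nothing about the size of the omitted Cantor set, and we do not know whether the gauge \eqref{gauge} is of the right order.

\section{Prerequisites}
Throughout $n\geq3$ and $N=n-1$. A mapping $f\in W^{1,1}_{\rm loc}(\R^n,\R^n)$ has \emph{finite distortion} if $J_f\in L^1_{\rm loc}$ and
$$|Df(x)|^n\leq K(x)J_f(x)\quad\text{almost everywhere}$$
for a measurable, finite valued function $K\geq1$. The smallest such function is $K_f$. The mapping is \emph{$K$-quasiregular} if $K_f$ is bounded by the constant $K$, and \emph{locally quasiregular} if $K_f$ is locally bounded. For mappings of $\Rb=\R^n\cup\{\infty\}$ we use the spherical metric.

Suppose that $e^{pK_f}\in L^1_{\rm loc}$. Then $|Df|^n/\log(e+|Df|)$ is locally integrable, $f$ is continuous, and $f$ is either constant or open and discrete. Moreover, for any mapping with this Sobolev regularity and non-negative Jacobian, the pointwise and distributional Jacobians agree. See \cite{HK,IM} for these facts. It follows that
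\begin{equation}\label{parts}
\int\varphi\,f^*(d\alpha)=-\int d\varphi\wedge f^*\alpha
\end{equation}
for smooth $(n-1)$-forms $\alpha$ and compactly supported Lipschitz functions $\varphi$. Indeed, for $\alpha=a\,dz_2\wedge\dots\wedge dz_n$ apply the last fact locally to $f$ and to $(a\circ f+Cf_1,f_2,\dots,f_n)$ with $C$ large.

\medskip
The examples are built from piecewise linear (PL) maps. In Section \ref{sec:ext} all manifolds, balls, maps and isotopies are PL and all manifolds are oriented. A \emph{disc} is a ball of codimension one. Besides general position and regular neighbourhoods we use the following standard facts, see \cite{RS,Hu}.
\begin{itemize}
\item[(P1)] The closure of the complement of a $k$-ball in $\Sp^k$ is a ball. A homeomorphism between the boundaries of two balls extends to the balls, and the extension is unique up to isotopy relative to the boundary.
\item[(P2)] Two sense-preserving embeddings of a finite disjoint union of $k$-balls into the interior of a connected $k$-manifold, $k\geq 2$, are ambient isotopic. A sense-preserving homeomorphism of $\Sp^k$ is isotopic to the identity.
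\item[(P3)] Let $C$ be a submanifold of codimension zero, and let $P$ be a ball in the interior of the ambient manifold that meets $C$ exactly in a disc of $\partial P\cap\partial C$. Then an ambient homeomorphism supported in any given neighbourhood of $P$ takes $C$ onto $C\cup P$. In particular $C$ is a ball if and only if $C\cup P$ is.
\end{itemize}

A PL map is \emph{non-degenerate} if it is injective on each simplex of some triangulation. A non-degenerate map between $k$-manifolds is \emph{positive} if it preserves the orientation of every $k$-simplex. On a compact manifold a positive map is Lipschitz with Jacobian bounded from below, so it has bounded distortion. It is locally injective outside a subpolyhedron of codimension two. An \emph{isotopy} of positive maps is a family $g_t$ of positive maps for which $(x,t)\mapsto(g_t(x),t)$ is PL.

If a non-degenerate map into $\Sp^k$ reverses the orientation of a $k$-simplex, then by (P1) we can keep its boundary values and send the simplex onto the complementary ball instead. This device, due to Alexander \cite{A}, will be called \emph{flipping}. Flipping all such simplices gives a positive map.

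\section{Size of the omitted set}
We follow the scheme of Bonk and Poggi-Corradini \cite{BP}, but make every estimate depend only on an integral mean of $K=K_f$. Let $f$ be as in Theorem \ref{thin}, and let $\chi$ be the chordal metric with $\chi(z,\infty)=(1+|z|^2)^{-1/2}$. For $a\in E$ let $F_a:\R^n\to\R^n$ be $f$ followed by a rotation of the sphere that takes $a$ to $\infty$. Set
$$u_a=\log\frac1{\chi(f,a)},\qquad d\mu=\frac{J_{F_a}\,dx}{(1+|F_a|^2)^{n}},\qquad d\nu_a=\frac{J_{F_a}\,dx}{(1+|F_a|^2)^{n/2}}.$$
The measure $\mu$ is non-zero and does not depend on $a$, and $|\nabla u_a|^n\,dx\leq K\,d\nu_a$.

\begin{lemma}\label{cacc}
Let $\zeta\geq0$ be Lipschitz with compact support, and write $A=\int\zeta^n\,d\mu$ and $c=\int K^{n-1}|\nabla\zeta|^n\,dx$. Then for $a\in E$ and $T\geq1$
\begin{equation}\label{upper}
\int_{\{u_a\leq T\}}\zeta^n\,d\nu_a\leq C(TA+cT^n).
\end{equation}
If $u_a\leq T$ on the support of $\zeta$, then
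\begin{equation}\label{lower}
A\leq CcT^{n-1}.
\end{equation}
Here $C$ depends only on $n$.
\end{lemma}
\begin{proof}
Let $v(z)=\frac12\log(1+|z|^2)$, so that $u_a=v\circ F_a$. Put $\theta(r)=\int_0^rt^{n-1}(1+t^2)^{-n}dt$, and let $\alpha$ be the contraction of the volume form $dz$ with the smooth vector field $\theta(|z|)|z|^{-n}z$. Then
$$d\alpha=e^{-2nv}dz,\qquad |\alpha|\leq Ce^{-(n-1)v},\qquad dv\wedge\alpha=w\,dz,$$
where $w\geq0$ and $e^{-nv}\leq C(w+e^{-2nv})$. Denote $I=\int\zeta^ne^{-u_a/T}d\nu_a$. Formula \eqref{parts} for $F_a$, the form $e^{-v/T}\alpha$ and the function $\zeta^n$, followed by H\"older's inequality, gives
$$\frac1T\int\zeta^ne^{-u_a/T}w(F_a)J_{F_a}\,dx\leq A+Cc^{1/n}I^{(n-1)/n}.$$
Hence $I\leq CT(A+c^{1/n}I^{(n-1)/n})$, and Young's inequality yields \eqref{upper}. If $u_a\leq T$ on the support of $\zeta$, we use the form $\alpha$ in the same way and obtain
$$A\leq Cc^{1/n}\Big(\int\zeta^nd\nu_a\Big)^{(n-1)/n}\leq Cc^{1/n}(TA+cT^n)^{(n-1)/n}.$$
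This implies \eqref{lower}.
\end{proof}

We also need a lower bound for $\nu_a$. Let $B$ be a ball of radius $\rho$, let $a,b\in E$ satisfy $\chi(a,b)\geq2e^{-T/2}$, and suppose that both $u_a$ and $u_b$ exceed $T$ somewhere in $2B$. Since $f$ is open, these functions obey the maximum principle. So each sphere $\partial(tB)$, $2<t<3$, contains a point with $u_a>T$ and a point with $u_b>T$, and at the latter $u_a\leq T/2$. Put
$$U_a=3B\cap\{T/2<u_a<T\}.$$
Apply the Sobolev embedding on these spheres, with the exponent $s=n^2/(n+1)>n-1$, to $u_a$ truncated at the levels $T/2$ and $T$. Integration in $t$ gives $T^s\leq C\rho^{s-n}\int_{U_a}|\nabla u_a|^s dx$. As $s/(n-s)=n$, H\"older's inequality leads to
\begin{equation}\label{osc}
T^n\leq C\nu_a(U_a)\Big(\frac1{|B|}\int_{U_a}K^n\,dx\Big)^{1/n}.
\end{equation}

\begin{lemma}\label{cover}
There is $c_0=c_0(n)>0$ with the following property. Let $B$ be a ball with $\mu(4B)\leq D\mu(B)$, and set
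$$K_B=\Big(\frac1{|4B|}\int_{4B}K^n\,dx\Big)^{1/n},\qquad T=\frac{c_0\,\mu(B)^{1/(n-1)}}{K_B}.$$
If $T\geq1$, then $E$ can be covered by $C(n,D)K_B^{n^2}$ chordal balls of radius $2e^{-T/2}$.
\end{lemma}
\begin{proof}
Use \eqref{lower} with a standard cutoff function between $B$ and $2B$, for which $c\leq CK_B^{n-1}$. If $c_0$ is small, it shows that every $u_a$ exceeds $T$ somewhere in $2B$. With a cutoff between $3B$ and $4B$, the estimate \eqref{upper} gives $\nu_a(U_a)\leq CK_B^{n-1}T^n$.

Take a maximal $2e^{-T/2}$-separated subset of $E$. We may assume that it has at least two points. For each of its points $a$ the inequality \eqref{osc} now gives
$$\frac1{|B|}\int_{U_a}K^n\,dx\geq C^{-1}K_B^{-n(n-1)}.$$
These sets $U_a$ are disjoint, so their number is at most $CK_B^{n^2}$.
\end{proof}

\subsection{Proof of Theorem \ref{thin}}
We may assume that $E$ contains two points $a$ and $b$. Let us first show that $\mu(\R^n)=\infty$. By \eqref{mean}, the logarithmic cutoff between $B(0,r)$ and $B(0,r^2)$ has $c\leq C\log^{1-n}r$. Letting $r\to\infty$ in \eqref{lower} we see that $u_a$ and $u_b$ are unbounded. If $\mu$ were finite, \eqref{upper} would give $\nu_a(\{u_a\leq T\})\leq CT$. Then \eqref{osc}, used in large balls centred at the origin, would give $T^n\leq CT$ for all large $T$, which is absurd.

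Next we locate a good ball by a quantitative form of Rickman's hunting lemma \cite[Lemma 2.1]{BP}. Choose $D=D(n)$ so that every ball of radius $4$ is covered by $D/2$ balls of radius $1/4$ centred in it. Start from $B_1=B(0,r)$ with $r$ large. If $B_j$ has radius $r/j^2$ and $\mu(4B_j)>D\mu(B_j)$, there is a ball $B_{j+1}$ of radius $r/(j+1)^2$, centred in $4B_j$, with $\mu(B_{j+1})\geq2\mu(B_j)$. All the balls $4B_j$ lie in $B(0,7r)$, which has finite mass. Thus the process stops at a ball $B=B_j$ with
$$\mu(4B)\leq D\mu(B)\qquad\text{and}\qquad\mu(B)\geq2^{j-1}\mu(B(0,r)).$$
As in \cite{Hi}, Jensen's inequality on the selected small ball links the mean of the distortion to its exponential integral. By \eqref{mean} the average of $e^{pK}$ over $4B$ is at most $Cj^{2n}$, and so
$$K_B\leq C\log(j+1)\leq C\log\log\mu(B).$$
For large $r$ the number $T$ of Lemma \ref{cover} is therefore at least $\mu(B)^{1/n}$. With $\delta=4e^{-T/2}$ the lemma covers $E$ by at most
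$$C(\log\log\mu(B))^{n^2}\leq C/h(\delta)$$
sets of diameter at most $\delta$. Since $\delta\to0$ as $r\to\infty$, the proof is complete.

\section{Extension of branched covers}\label{sec:ext}
We begin with a local way to raise the degree of a positive map. Let $k\geq2$, let $I\subset\Sp^k$ be a ball, and divide $\partial I$ into two discs whose common boundary is called the \emph{equator}. Two further discs spanning the equator cut $I$ into three slices $I_1,I_2,I_3$, with $I_2$ in the middle. Fix a positive map $w:I\to\Sp^k$, equal to the identity on $\partial I$, that takes $I_1$ and $I_3$ homeomorphically onto $I$ and $I_2$ homeomorphically onto the complementary ball. The four discs go alternately onto the two halves of $\partial I$.

Let $g:M\to\Sp^k$ be positive, and injective on a ball $U\subset\inter M$. To \emph{add a bubble} on $U$ is to replace $g|U$ by $\theta\circ w\circ\phi$, where $\phi:U\to I$ and $\theta:\Sp^k\to\Sp^k$ are sense-preserving homeomorphisms with $\theta\circ\phi=g$ on $\partial U$. A generic point then gains one preimage. Note that three balls which are glued together and mapped in the same pattern as the slices always form a bubble, since $\phi$ can be defined slice by slice. Several bubbles are added one after another, and a later one may lie on an earlier one.

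\begin{lemma}\label{move}
Let $M$ be connected and $g:M\to\Sp^k$ positive. Any two maps obtained from $g$ by adding $b$ bubbles are joined by a finite chain of isotopies, each supported in a ball in $\inter M$.
\end{lemma}
\begin{proof}
Let $b=1$. By (P1) we may assume that $\theta\circ\phi=g$ on all of $U$. By (P1) again, the bubble is then determined by the embedding $j=\phi^{-1}$, up to an isotopy supported in $U$. If $s_t$ is an ambient isotopy of $\Sp^k$ with $s_t(I)\subset I$, the pairs $(js_t,\theta s_t)$ define an isotopy of bubbles. So a bubble can be made arbitrarily small. If $g$ is injective on a ball $O$ that contains the bubble in its interior, and $h_t$ is an ambient isotopy supported in $O$, we can use the pairs $(h_tj,\,gh_tg^{-1}\theta)$, with $gh_tg^{-1}$ extended by the identity. By (P2) all bubbles inside $O$ are thus equivalent. The claim follows because the set where $g$ is locally injective is connected.

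For $b>1$ take, by induction, a chain for the first $b-1$ bubbles. Before each of its steps move the last bubble out of the supporting ball, and at the end move it to its final position.
\end{proof}

From now on $S$ denotes the $N$-sphere obtained by gluing two copies of $[0,1]^N$, the \emph{front} and the \emph{back}, along their boundaries. We give $S$ the flat metric. The map $\Lambda$ below is of Latt\`es type, see \cite{M}.

\begin{lemma}\label{lattes}
Let $m$ be a power of two. There is a positive map $\Lambda:S\to S$ whose differential is almost everywhere $m$ times an isometry. For every ball $D\subset S$ it is isotopic to a map obtained from the identity by adding $m^N-1$ bubbles inside $D$.
\end{lemma}
\begin{proof}
Let $W_j:S\to S$ replace $x_j$ by $1-|2x_j-1|$, and interchange front and back where $x_j\geq1/2$. The four half-cubes lie cyclically around the sphere $\{x_j=1/2\}\cap\partial[0,1]^N$ and are mapped alternately onto the front and the back. Hence $W_j$ is a homeomorphism with one bubble added. By (P2) and Lemma \ref{move} it is isotopic to the identity with one bubble in any given ball.

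Let $\Lambda$ be the iterate of $W_1\circ\dots\circ W_N$ with expansion factor $m$. We use the following observation.
\begin{equation}\label{compose}
\parbox{0.82\textwidth}{If $W$ is the identity with $b$ bubbles inside a ball $D$ that is evenly covered by $g$, then $W\circ g$ is $g$ with $b$ bubbles in each component of $g^{-1}(D)$.}
\end{equation}
By induction any composition of $l$ of the maps $W_j$ is isotopic to the identity with $2^l-1$ bubbles, and Lemma \ref{move} places these where we wish.
\end{proof}

The next lemma says that once enough bubbles are allowed, the only obstruction to extending a branched cover is homological. Let $B_1,\dots,B_q\subset\Sp^n$, $q\geq1$, be disjoint balls and $Y=\Sp^n\setminus\bigcup\inter B_i$. Let $V$ be a compact connected $n$-manifold, and let $\Sigma_1,\dots,\Sigma_q\subset\partial V$ be disjoint, non-empty, compact and connected $N$-manifolds. We call them the \emph{ends} of $V$, and the rest of $\partial V$ its \emph{side}. Attach collars along the level $0$ to obtain
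$$V^+=V\cup\bigcup_i\big(\Sigma_i\times[0,1]\big),\qquad Y^+=Y\cup\bigcup_i\big(\partial B_i\times[0,1]\big).$$

\begin{lemma}\label{ext}
Let $g:\partial V\to Y$ be non-degenerate with $g_*[\partial V]=0$ in $H_N(Y)$. Assume that $g|\Sigma_i$ is a positive map into $\partial B_i$, for the boundary orientations of $V$ and $Y$. Then the following holds for all large $b$. If each $g_i$ is isotopic, relative to $\partial\Sigma_i$, to $g|\Sigma_i$ with $b$ bubbles added, then there is a positive map $F:V^+\to Y^+$ such that $F=g$ on the side,
$$F=g\times\id\ \text{ on }\partial\Sigma_i\times[0,1]\qquad\text{and}\qquad F=(g_i,1)\ \text{ on }\Sigma_i\times\{1\}.$$
\end{lemma}
\begin{proof}
Regard $\partial B_i\times[0,1]$ as a collar inside $B_i$. Let $B_i'\subset B_i$ be the ball bounded by $\partial B_i\times\{1/2\}$, and put $C_i=\Sigma_i\times[1/2,1]$.

\emph{Step 1: an extension with islands.} The space $Y$ is homotopy equivalent to a wedge of $q-1$ spheres of dimension $N\geq2$. So the only obstruction to extending $g$ to a map $V\to Y$ lies in $H^n(V,\partial V;\pi_N(Y))\cong H_N(Y)$, and it equals $g_*[\partial V]=0$. By general position we may take the extension to be PL and non-degenerate. Flip the simplices on which it reverses orientation, say $k$ of them, and continue it by $g\times\id$ to the collars. We obtain a positive map $F:V^+\to\Sp^n$. The set $F^{-1}(B_i')$ consists of $C_i$ and of $k$ balls, one inside each flipped simplex, which are mapped homeomorphically onto $B_i'$. We call these balls \emph{islands}.

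\emph{Step 2: joining the islands to the ends.} Remove from $\inter V^+$ the islands, the sets $C_i$ and the points where $F$ is not locally injective. What remains is connected. In it draw a tree with one leg ending on the boundary of each island and one leg ending in the interior of each $\Sigma_i\times\{1/2\}$, at points where $F$ is locally injective. Since $n\geq3$, general position lets us assume that $F$ is injective on the tree. Then $F$ is injective on a small regular neighbourhood $U$ of the tree, which is a ball.

The ball $U$ meets each island and each $C_i$ in a ball, which we call a \emph{cap}. The boundary of a cap consists of a disc $c\subset\partial U$ and a disc $c'$ that is mapped into $\partial B'_i$. By (P2) there is an equator of $\partial U$ that cuts each of the discs $c$ into two half-discs in the standard way. Add a bubble on $U$ with this equator. Denote its slices by $U_1,U_2,U_3$ and the new map by $F_1$.

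Fix $i$ and consider the $k+1$ caps that $F$ maps into $B_i'$. The set $U\cap F_1^{-1}(B_i')$ consists of a copy of the ball $\overline{B_i'\setminus F(U)}$ in $U_2$ and of two copies of each cap, one in $U_1$ and one in $U_3$. Each copy of a cap is attached to the middle ball along a half-disc. Hence this set is a ball by (P3), and it meets $\partial U$ in the original $k+1$ discs $c$. Along $k$ of these discs it is joined to the remaining parts of the islands, and the union is again a ball. Thus $F_1^{-1}(B_i')$ arises from $C_i$ by removing its cap and attaching another ball along the same disc $c$.

Apply (P3) first to the removed balls and then to the attached ones. This gives a homeomorphism $H$ of $V^+$ with $H(C_i)=F_1^{-1}(B_i')$ for all $i$. It is the identity on $\partial V^+$, and also on $\Sigma_i\times\{1/2\}$ outside a disc slightly larger than $c'$. The map $F_1\circ H$ has no islands.

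\emph{Step 3: the new map on the ends.} In the frontier of $F_1^{-1}(B_i')$, the disc $c'\subset\Sigma_i\times\{1/2\}$ has been replaced by the union of the following pieces, each mapped injectively:
\begin{itemize}
\item a copy $\Pi\subset U_2$ of the sphere $\partial B_i'$ with the $k+1$ holes $F(c')$;
\item for each cap, two copies $c_1'\subset U_1$ and $c_3'\subset U_3$ of $c'$;
\item for each island, its boundary with $c'$ removed, which we denote by $c_2'$.
\end{itemize}
Consider the cap of an island. The discs $c_1'$ and $c_3'$ are glued to the two halves of the rim of the corresponding hole in $\Pi$, and their other boundary halves are glued to $c_2'$. They are mapped onto $F(c')$, while $c_2'$ is mapped onto the complementary disc of $\partial B_i'$. So $c_1',c_2',c_3'$ are the slices of a bubble that fills this hole. Undo these $k$ bubbles. Then $\Pi$ has only the hole that belongs to the cap of $C_i$, and for this cap $c_1',\Pi,c_3'$ are the slices of a bubble that replaces $c'$.

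Consequently the restriction of $F_1\circ H$ to $\Sigma_i\times\{1/2\}$ is $g|\Sigma_i$ with $k+1$ bubbles, precomposed with a homeomorphism supported in a disc. By (P1) that homeomorphism is isotopic to the identity.

\emph{Step 4.} Each repetition of Step 2, now without islands, adds one bubble to every end. In this way we reach any $b\geq k+1$. By Lemma \ref{move} the map on $\Sigma_i\times\{1/2\}$ is then joined to $g_i$ by an isotopy $g_{i,t}$, $1/2\leq t\leq1$, that is constant on $\partial\Sigma_i$. Redefining the map on $C_i$ as $(g_{i,t}(x),t)$ completes the proof.
\end{proof}

\section{Examples}
We first construct the factors of the infinite composition.

\begin{proposition}\label{block}
Let $A\subset\Rb\setminus\overline{B}(0,1)$ be a finite set with at least two points, and for $a\in A$ let $\gamma_a$ be a M\"obius transformation with $\gamma_a(a)=0$. There are $K\geq1$ and $r>0$ for which the balls $B_a=\{|\gamma_a|\leq r\}$ and $\overline B(0,1)$ are pairwise disjoint and the following holds. For arbitrarily large $L$ there is a $K$-quasiregular mapping $R:\Rb\to\Rb$ such that
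\begin{itemize}
\item[(a)] $R^{-1}(R(B_a))=B_a$ for $a\in A$,
\item[(b)] $|\gamma_a\circ R|=\delta\,(|\gamma_a|/r)^\beta$ on $B_a$, for some $\beta>0$ and $0<\delta\leq1/L$,
\item[(c)] $R(x)=Lx$ for $|x|\leq1/L$.
\end{itemize}
\end{proposition}

\subsection{Proof of Proposition \ref{block}}
Write $A=\{a_1,\dots,a_q\}$ and call the indices $1,\dots,q$ \emph{colours}. Fix a power $\eta$ of $1/2$ with $(q+3)\eta<1-2^{-1/n}$, and put $c_i=(i+1)\eta$. Fix $\lambda=2^{p}\geq2/\eta$ with $p\equiv1\pmod N$. Then
$$d=\lambda^n/2=m^N,$$
where $m$ is a power of two. Let $\Lambda$ be the map of Lemma \ref{lattes} for this $m$.

\medskip
\emph{Step 1: the tubes.} Cubes of generation $k$ are the closed cubes of the grid $\lambda^{-k}\Z^n$. We define subcomplexes $Z_1^k,\dots,Z_q^k$ of this grid so that no cube of generation $k$ meets two of them. Let $\Omega_i^k$ be the closed $\eta\lambda^{-k}$-neighbourhood of $Z_i^k$ in the maximum norm. A cube of generation $k$, or a facet of it, is \emph{free} if it is not contained in any $Z_i^k$.

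Let $Z_q^0$ be the complement of a large open cube. Let $Z_1^0,\dots,Z_{q-1}^0$ be lattice points in this cube, far from each other and from $Z_q^0$. We obtain $Z_i^{k+1}$ from $\Omega_i^k$ by making the following additions in every free cube $P$ of generation $k$, which we normalize to be $[0,1]^n$.
\begin{itemize}
\item To each colour $i$ add the point $(c_i,\dots,c_i)$ and the perpendicular segments from it to the free facets of $P$.
\item If $P$ meets $Z_j^k$, add to colour $j$ the edges of $[\eta,1-\eta]^n$ and of $[\eta,c_j]^n$.
\item To colour $q$ add cubes of generation $k+1$ from the box $[c_q,1-2\eta]^n$, in lexicographic order, until exactly $d$ free cubes of generation $k+1$ remain in $P$.
\end{itemize}
The last addition is possible because $\Omega_j^k$ misses $(\eta,1-\eta)^n$ and the box has volume greater than $1/2$.

Let us check that the colours stay apart. A point on a segment or edge of colour $i$ has at least $N$ coordinates in $\{c_i\}$, or in $\{\eta,c_j,1-\eta\}$ if $i=j$. Since $2N>n$, segments and edges of different colours are disjoint. Those of colour $i<q$ miss the box. A segment of colour $i\neq j$ comes within distance $\eta$ of no proper face of $P$ other than its own free facet, so it misses $\Omega_j^k$. Thus the colours lie in disjoint subcomplexes of the grid $\eta\lambda^{-k}\Z^n$. As $\eta\lambda\geq2$, no cube of generation $k+1$ meets two of them.

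We claim that for a free cube $P$ of generation $k$ and for $l\in\{k+1,k+2\}$ the sets
\begin{equation}\label{conn}
P\cap Z_i^l\quad(1\leq i\leq q)\qquad\text{and}\qquad\inter P\setminus\bigcup_iZ_i^l
\end{equation}
are non-empty and connected. Let $l=k+1$. The set $P\cap\Omega_j^k$ is a union of boxes, each containing a vertex of $[\eta,1-\eta]^n$. The added cubes form a connected set attached to $(c_q,\dots,c_q)$. This proves the claim for the colours. The set $\inter P\setminus\bigcup_i\Omega_i^k$ is star-shaped about the centre of $P$, and it remains connected when the whole box is removed. A point of the box outside the added cubes can leave the box by increasing its coordinates. Finally, segments do not disconnect a domain in $\R^n$.

Let $l=k+2$. By the previous case, the free cubes $Q\subset P$ of generation $k+1$ are linked to each other through free facets. The claim holds in each $Q$, and every colour, as well as the complement of the colours, crosses every free facet. The only remaining part of colour $i$ is the connected set $P\cap\Omega_i^{k+1}$, which meets some $Q$. This proves the claim.

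The set $\Omega_i^l$ is a regular neighbourhood of $Z_i^l$, and $\Omega_i^l\subset\inter\Omega_i^{l+1}$. Its boundary $\Sigma_i^l$ is a PL manifold that crosses the hyperplanes of the grid $\lambda^{-l}\Z^n$ perpendicularly. We orient it as the boundary of the complement of $\Omega_i^l$. By \eqref{conn} both $P\cap\Omega_i^l$ and $P\setminus\Omega_i^l$ are connected, and hence so is $P\cap\Sigma_i^l$ by the Mayer--Vietoris sequence. Write $\Sigma_{P,i}=P\cap\Sigma_i^{k+1}$. We obtain three kinds of compact connected manifolds with connected ends, which we call \emph{pieces}.
\begin{itemize}
\item $V_{P,i}=P\cap(\Omega_i^{k+2}\setminus\inter\Omega_i^{k+1})$. Its inner end is $\Sigma_{P,i}$. Its outer end is the union of the sets $\Sigma_{Q,i}$ over the $d$ free cubes $Q\subset P$ of generation $k+1$.
\item $X_P=P\setminus\bigcup_i\inter\Omega_i^{k+1}$, with the $q$ ends $\Sigma_{P,i}$.
\item $V_i=\Omega_i^1\setminus\inter\Omega_i^0$, with inner end $\Sigma_i^0$ and outer end $\Sigma_i^1$.
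\end{itemize}
Here $V_{P,i}$ is connected because $P\cap\Omega_i^{k+2}$ and $\Sigma_{P,i}$ are. For $V_i$ the same arguments apply with $\Rb$ in place of $P$. The sides of $V_{P,i}$ and $X_P$ lie in $\partial P$, and $V_i$ has no side. After normalizing $P$, every piece is a subcomplex of a fixed grid. So there are only finitely many \emph{types} of pieces and of sets $\Sigma_{P,i}$. All choices below are made once for each type.

\medskip
\emph{Step 2: boundary values.} The target for $V_{P,i}$ and $V_i$ is $S\times[0,1]$, with the outer end going to level $0$. Its \emph{front box} is the front of $S$ times $[0,1]$. The target $Y$ for $X_P$ consists of two copies, front and back, of a box in $\R^n$. They are glued along the boundary, except over the interiors of $q$ disjoint unit $N$-cubes in one facet. This is a sphere with $q$ holes, and we identify each oriented boundary component with $S$, front to front.

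For $l\geq1$ triangulate the grid $\eta\lambda^{-l}\Z^n$ by dividing each cube into $n!$ simplices according to the order of the coordinates. These triangulations refine one another and contain $\Sigma_i^l$ as a subcomplex. Fix $2^n$ points in general position inside the front of $S$, indexed by $(\Z/2\Z)^n$. Send the vertex $\eta\lambda^{-l}z$ to the point with index $z$ modulo $2$, extend affinely, and flip. This gives a positive map $\Sigma_i^l\to S$ that takes the $(N-1)$-skeleton, and so every $\partial\Sigma_{P,i}$, into the front. Define its \emph{degree} on $\Sigma_{P,i}$ as the number of preimages there of a generic point of the back. By adding bubbles we make all these degrees equal to one number $s_0$. Call the resulting maps $g^l$.

Next we extend these maps to the sides of $V_{P,i}$ and $X_P$. Take the barycentric subdivision of the triangulated grid $\eta\lambda^{-k-2}\Z^n$. A simplex of the side meets at most one end, and it does so in a face on which the map is already affine and injective. Send the remaining vertices to points in the interior of the front box, depending only on the normalized position of the vertex modulo $\Z^n$, and extend affinely. The maps of adjacent pieces then agree. There are finitely many types, so a generic choice of the points makes all the maps non-degenerate.

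The group $H_N$ of either target is detected by intersection with arcs that join the boundary components through the back box. Such arcs miss the image of the side. Hence the homological condition of Lemma \ref{ext} holds as soon as the degrees on all ends of the piece agree. This is the case for $X_P$. For $V_{P,i}$ we achieve it by adding $(d-1)s_0$ bubbles to the inner end. For $V_i$ we use on the sphere $\Sigma_i^0$ a homeomorphism onto $S$ with the right number of bubbles.

Now fix a large number $s$, and let $G^l$ be obtained from $g^l$ by adding $s-s_0$ bubbles to each $\Sigma_{P,i}$. Choose a ball $D$ inside the back of $S$ that is evenly covered by each of the finitely many types of maps $G^l|\Sigma_{P,i}$. Let $W$ be the identity with $d-1$ bubbles inside $D$. By \eqref{compose}, $W\circ G^l$ is obtained from $g^l$ by adding bubbles, and it has degree $ds$ on each $\Sigma_{P,i}$. If $s$ is large enough, Lemmas \ref{move} and \ref{ext} therefore give positive maps of all the collared pieces into the collared targets, with the chosen values on the sides and the following values on the ends:
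\begin{itemize}
\item for $V_{P,i}$, the map $G^{k+2}$ on the outer end and $W\circ G^{k+1}$ on the inner end;
\item for $X_P$, the map $G^{k+1}$ on every end;
\item for $V_i$, the map $G^1$ on the outer end and some positive map $G^0$ on the inner end.
\end{itemize}

\medskip
\emph{Step 3: assembling the pieces.} Give every collar over $\Sigma_i^l$ the length $\lambda^{-l}$. For each $l\geq0$ the maps above fit together to a map of the layer $\Omega_i^{l+1}\setminus\inter\Omega_i^l$, with its two collars, into $S\times[0,3]$. If $l\geq1$, attach one more collar to the inner end and map it by $(W_t\circ G^l,3+t)$, where $W_t$ is an isotopy from $W$ to $\Lambda$. If $l=0$, attach the cylinder $\Sigma_i^0\times[0,\infty)$ instead and map it by $(G^0,3+t)$. Denote the resulting map of the enlarged layer into $S\times[0,\infty)$ by $(F^l,T^l)$. It equals $(G^{l+1},0)$ on the outer end, and for $l\geq1$ it equals $(\Lambda\circ G^l,4)$ on the inner end. By finiteness of types its distortion is bounded independently of $l$.

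Fix $\ell\geq2$. Let $X$ be the union of the collared pieces $X_P$ over the free cubes $P$ of generation $\ell-1$. Let $\mathcal X$ be obtained by gluing to $X$, for each colour, the enlarged layers $\ell-1,\dots,0$ in succession. Let $\mathcal Y$ be $Y^+$ with a cylinder $S\times[0,\infty)$ attached to each boundary component. Define $\mathcal R:\mathcal X\to\mathcal Y$ on $X$ by Step 2. Map the layer $l$ of colour $i$ into the $i$th cylinder by
$$\mathcal R=\big(\Lambda^{j}\circ F^l,\ t_l+m^{j}T^l\big),\qquad j=\ell-1-l,\qquad t_l=4\,\frac{m^j-1}{m-1}.$$
The definitions agree on common ends. The map $(y,t)\mapsto(\Lambda^j(y),m^jt)$ has conformal differential almost everywhere. Hence $\mathcal R$ is locally Lipschitz, and its distortion is bounded independently of $\ell$.

\medskip
\emph{Step 4: returning to the sphere.} Let $X_0=\R^n\setminus\bigcup_i\inter\Omega_i^0$, a cube with $q-1$ cubical holes. Without its infinite cylinders, $\mathcal X$ is $X_0$ with at most three collars inserted along each $\Sigma_i^l$. Consider the points whose distance from $Z_i^l$, in the maximum norm, lies between $\eta\lambda^{-l}/2$ and $\eta\lambda^{-l}$. They form a collar of $\Sigma_i^l$ with uniform bi-Lipschitz constants. Indeed, after scaling by $\lambda^l$, it is parametrized by applying in each coordinate the piecewise linear map that moves the points $\Z\pm\eta$ to $\Z\pm t$, where $\eta/2\leq t\leq\eta$. These collars are disjoint for $1\leq l\leq\ell$, so each of them can absorb the inserted ones. For $l=0$ we use a fixed collar of $\partial X_0$. Thus the compact part of $\mathcal X$ is uniformly bi-Lipschitz equivalent to $X_0$, by a map that is the identity on the pieces $X_P$ in $X$.

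Fix $r_0>0$ so small that the balls $\{|\gamma_a|\leq r_0\}$ and $\overline B(0,1)$ are disjoint. Both $X_0$ and $Y^+$ can be mapped onto $\Rb\setminus\bigcup_a\{|\gamma_a|<r_0\}$ by sense-preserving bi-Lipschitz homeomorphisms that respect the colours. We extend these radially in the charts $\gamma_a$, so that the level $t$ of a cylinder goes to $\{|\gamma_a|=r_0e^{-t}\}$. This identifies $\mathcal X$ and $\mathcal Y$ quasiconformally with $\Rb\setminus A$, and $\mathcal R$ becomes a quasiregular mapping $R$, which extends by $R(a)=a$.

The identifications can be chosen so that (c) holds. Inside one of the pieces $X_P$ in $X$ take a ball $B(x_\ell,\rho_\ell)$, with $\rho_\ell$ comparable to $\lambda^{-\ell}$, on which $\mathcal R$ is affine with image inside a simplex of $Y^+$. The maps $x\mapsto\mathcal R(x_\ell+\rho_\ell x)$ of the unit ball come from a finite list. For each of them choose, by (P2), an identification of $Y^+$ that inverts it. The points $x_\ell$ stay in a compact subset of $\inter X_0$. So the identification of $X_0$ can be taken to be the translation by $-x_\ell$ in a ball of fixed radius about $x_\ell$, with uniform constants. Then for large $\ell$ property (c) holds with $L=1/\rho_\ell$, and $K$ is independent of $\ell$.

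Put $r=r_0/e$. The level $t$ of the $i$th cylinder of $\mathcal X$ is mapped onto the level $t_0+m^{\ell-1}(3+t)$ of the $i$th cylinder of $\mathcal Y$. No other point is mapped above the level $t_0+3m^{\ell-1}$ of that cylinder. This gives (a) and (b) with $\beta=m^{\ell-1}$ and $\delta\leq r_0\exp(-m^{\ell-1})$, which is less than $1/L$ for large $\ell$. The proposition is proved.

\subsection{Proof of Theorem \ref{slow}}
It is essential that the distortion bounds are fixed before the degrees are chosen. Let $A_1$ consist of three points outside $\overline B(0,1)$, with arbitrary charts $\gamma_a$. Given $A_j$ and its charts, Proposition \ref{block} provides $K_j$, $r_j$ and the balls $B_a$, $a\in A_j$. Let $\tau_a$ be the reflection in $\partial B_a$ and set
$$A_{j+1}=\{\tau_a(b):a,b\in A_j,\ a\neq b\},\qquad\gamma_{\tau_a(b)}=\gamma_b\circ\tau_a .$$
This determines all the constants $K_j$.

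Call a ball $B=\{|\gamma_a|\leq t\}$ \emph{good} for a mapping $F$ of the sphere if $F^{-1}(F(B))=B$ and $|\gamma\circ F|=|\gamma_a|^\beta$ on $B$, for some M\"obius transformation $\gamma$ and some $\beta>0$. For quasiregular $F$ the image $F(B)$ is then a ball, and the balls with smaller $t$ are good as well. Disjoint good balls have disjoint images.

We construct $K_1\cdots K_j$-quasiregular mappings $F_j:\Rb\to\Rb$ for which the balls $B_a$, $a\in A_j$, are good. Let $R_j$ be a mapping given by the proposition for $A_j$, with a large number $L_j$ to be chosen, and put $F_1=R_1$. Given $F_j$, let $\tau_a'$ be the reflection in $\partial F_j(B_a)$ and define
$$\widetilde F_j=\begin{cases}\tau_a'\circ F_j\circ\tau_a&\text{on }B_a,\ a\in A_j,\\ F_j&\text{elsewhere.}\end{cases}$$
This mapping is continuous and has the same distortion bound as $F_j$. It takes each $B_a$ into $F_j(B_a)$, and it takes the rest of the sphere outside these balls. Hence for $b\neq a$ the ball $\tau_a(B_b)=\{|\gamma_{\tau_a(b)}|\leq r_j\}$ is good for $\widetilde F_j$. Set
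$$F_{j+1}=\widetilde F_j\circ R_{j+1}.$$
If $L_{j+1}\geq1/r_j$, then (a) and (b) show that the balls of $A_{j+1}$ are good for $F_{j+1}$. Their images are disjoint, they lie in the balls $F_j(B_a)$, and each $F_j(B_a)$ contains at least two of them. For large $L_{j+1}$ their chordal diameters are less than $1/j$. Therefore
$$E_0=\bigcap_{j\geq1}\ \bigcup_{a\in A_j}F_j(B_a)$$
is a Cantor set. Since the balls $B_a$ are good and miss $\overline B(0,1)$, the set $F_j(\overline B(0,1))$ misses $E_0$ for every $j$.

Choose $\rho_0$ with $\omega(\rho_0)\geq K_1$ and put $\rho_j=\rho_0L_1\cdots L_j$. When choosing $L_j$ we also require that $L_j\geq2$ and
$$\omega(\rho_j)\geq K_1\cdots K_{j+1}.$$
With $F_0=\id$, property (c) gives $F_{j+1}(x/L_{j+1})=F_j(x)$ for $|x|\leq1$ and $j\geq0$. So the formula
$$f(x)=F_j(x/\rho_j)\qquad\text{for }|x|\leq\rho_j$$
defines a locally quasiregular mapping $f:\R^n\to\Rb\setminus E_0$. It is a dilation on $B(0,\rho_0)$, and for $\rho_j\leq|x|\leq\rho_{j+1}$ we have
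$$K_f(x)\leq K_1\cdots K_{j+1}\leq\omega(|x|).$$
Composing with a sense-preserving M\"obius transformation that sends one point of $E_0$ to $\infty$ finishes the proof.

\subsection{Proof of Theorem \ref{main}}
We confine the distortion to a small set by precomposing with the following mapping. Its first step is a version, in all dimensions, of the mapping of Nicks and Sixsmith \cite{NS} that equals the identity in a half-space of $\R^3$.

\begin{lemma}\label{cusp}
There are a closed set $\mathcal C\subset\R^n$ of finite measure and a quasiregular mapping $\psi:\R^n\to\R^n$ which, outside $\mathcal C$, is bounded and agrees with a M\"obius transformation.
\end{lemma}
\begin{proof}
Write $y=(x,t)\in\R^N\times[0,\infty)$ and $y'=(x,0)$. We first find a locally Lipschitz map $\phi$ of this half-space into $\R^n$ with
\begin{equation}\label{phi}
\phi(y')=y',\qquad|\phi(y)-y'|+|D\phi(y)|\leq Ce^t,\qquad J_\phi(y)\geq e^{nt}/C.
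\end{equation}
By folding $\R^N$ onto $S$ we obtain a $\Z^N$-periodic positive map $g:\R^N\to\partial[-1,1]^n$, oriented so that $(x,t)\mapsto tg(x)$ is sense-preserving. Let $\Sigma\subset(0,1)^N$ be a small simplex that $g$ maps into the top facet. Take a PL map $\xi:\R^N\to\R^N\times\{0\}$ such that $\xi(x)-(x,0)$ is periodic and $\xi=0$ on $\Sigma$. Fix $\rho$ so large that the Jacobian of $\xi(x)+tg(x)$ is at least $t^N/C$ for $t\geq\rho$.

On the boundary of $V=[0,1]^N\times[0,1]$ prescribe the identity on the bottom and $\xi+\rho g$ on the top. Extend this by general position to a non-degenerate PL map on the remaining facets, with last coordinate in $[-\rho,\rho]$, so that the values on opposite facets differ by the corresponding unit vector. The image lies in a box $Y=[-\rho',\rho']^N\times[-\rho,\rho]$, and $\Sigma\times\{1\}$ is mapped positively into $\partial Y$.

Apply Lemma \ref{ext} with $q=1$, and identify $Y^+$ with $2Y$ by sending the point $(z,t)$ of the collar to $(1+t)z$. We get a Lipschitz map $\phi$ on $V\cup(\Sigma\times[1,2])$ with Jacobian bounded from below. It equals $t\rho g(x)$ on $\partial\Sigma\times[1,2]$ and $2\rho g_1(x)$ on $\Sigma\times\{2\}$, where $g_1$ is $g$ with bubbles added in $\Sigma$. Put $\phi=\xi+t\rho g$ on the rest of $[0,1]^N\times[1,2]$, and $\phi=\xi+2\rho e^{t-2}g_1$ for $t\geq2$. Extend so that $\phi(y)-y'$ is periodic. Since $\xi$ vanishes on $\Sigma$, where $g$ was changed, \eqref{phi} holds.

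Next we map the half-space onto a cusp. For $z=y+3e_n$ set
$$\kappa(y)=\Big(\frac{(z_1,\dots,z_N)}{(|z|+z_n)\log|z|},\ \log\log|z|\Big).$$
In the coordinates $v=(z_1,\dots,z_N)/(|z|+z_n)$ and $s=\log|z|$, where $|v|<1<s$, this is the map $(v/s,\log s)$. Hence $\kappa$ is a smooth, proper, sense-preserving quasiconformal embedding with $|D\kappa|\leq C$ and $|D^2\kappa|\leq C|D\kappa|$. Its image $\mathcal C$ lies in $\{(x,t):t\geq0,\ |x|\leq e^{-t}\}$, and so it has finite measure.

Let $\iota$ be a sense-preserving M\"obius transformation with its pole in $\inter\mathcal C$, and let $\sigma=\iota\circ\kappa$. Along the hyperplane $t=0$ the matrix $D\sigma$ has bounded distortion and $|D^2\sigma|\leq C|D\sigma|$. For $\delta>0$ define
$$\Psi(y)=\sigma(y')+D\sigma(y')\big(\delta\phi(y/\delta)-y'\big).$$
Then $\Psi=\sigma$ on the hyperplane, and by \eqref{phi}
$$\big|D\Psi(y)-D\sigma(y')D\phi(y/\delta)\big|\leq C\delta\,|D\sigma(y')|\,e^{t/\delta}.$$
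The matrix $D\sigma(y')D\phi(y/\delta)$ has positive determinant, and all its singular values are comparable to $|D\sigma(y')|e^{t/\delta}$. Thus $\Psi$ is quasiregular when $\delta$ is small. The mapping $\psi$ that equals $\Psi\circ\kappa^{-1}$ on $\mathcal C$ and $\iota$ elsewhere has the required properties.
\end{proof}

Let $\psi$ be $K$-quasiregular. Since $|\mathcal C|<\infty$, we can choose numbers $t_1<t_2<\dots$ tending to infinity such that $|\psi|<t_1$ outside $\mathcal C$ and
$$|\{|\psi|>t_j\}|\leq\frac{2^{-j}}{\Phi((j+1)K)}.$$
Let $\omega=1$ on $[0,t_1]$ and $\omega=j+1$ on $(t_j,t_{j+1}]$, and let $f_0$ be the mapping of Theorem \ref{slow} for this $\omega$. Then $f=f_0\circ\psi$ is non-constant and locally quasiregular, and it omits a Cantor set. Almost everywhere we have $K_f\leq K\omega(|\psi|)$ in $\mathcal C$ and $K_f=1$ outside $\mathcal C$. Hence
$$\int_{\{K_f>1\}}\Phi(K_f)\,dx\leq\Phi(K)\,|\mathcal C|+\sum_{j\geq1}2^{-j}<\infty .$$
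Replacing $f(x)$ by $f(Lx)$ multiplies the integral by $L^{-n}$, so for large $L$ it is less than $\epsilon$. This proves Theorem \ref{main}.

\end{document}
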